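# Aspherical Lagrangians in uniruled symplectic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a closed orientable aspherical Lagrangian in a closed uniruled symplectic manifold. We prove that a finite-index subgroup of $\pi_1(L)$ has nontrivial centre. In a uniruled projective manifold, some such central element bounds a disc of Maslov index 2 and positive area. This is Audin's conjecture, in Fukaya's form, for all uniruled projective manifolds, with no monotonicity assumption. It follows that a closed orientable prime 3-manifold is Lagrangian in a uniruled manifold if and only if it is Seifert fibred. We also show that no Sol manifold occurs, orientable or not, which answers a question of Mangolte and Welschinger.

## 1. Introduction

Write $\langle a_0,\dots,a_l\rangle_A$ for the genus zero Gromov–Witten invariants of a closed connected symplectic manifold $(X^{2n},\omega)$. We call $X$ *uniruled* if
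$$\langle \mathrm{pt},a_1,\dots,a_l\rangle_A\neq0\tag{1}$$
for some nonzero $A\in H_2(X;\mathbb Z)$ and some classes $a_i$ of even degree. This includes all uniruled projective manifolds and all manifolds called uniruled in [MW] (Lemma 7). The problem is to decide which manifolds are Lagrangian in such an $X$. It contains the corresponding problem for real loci of uniruled varieties.

### Previous results

- Viterbo and Eliashberg excluded negatively curved Lagrangians when $n\ge3$ [EGH, Theorem 1.7.5].
- Kollár [Ko], supplemented by [MW], classified the orientable real loci of uniruled threefolds, up to finitely many unspecified exceptions and connected sums with $\mathbb{RP}^3$ and $S^1\times S^2$. Huisman and Mangolte [HM] realised every orientable Seifert manifold.
- Mangolte and Welschinger [MW] asked whether uniruled six-manifolds contain Sol Lagrangians. They proved that a Lagrangian Sol torus bundle bounds a symplectic disc of Maslov index zero, so it cannot be monotone.
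- Audin's conjecture predicts a disc of Maslov index 2 on every Lagrangian torus in $\mathbb C^n$. Cieliebak and Mohnke proved it, also in $\mathbb{CP}^n$ [CM]. Fukaya [Fu06] outlined a proof for aspherical spin Lagrangians in these two spaces, and suggested an extension to uniruled manifolds. Irie [Ir] completed the case of $\mathbb C^n$, and Damian [Da] treated monotone cases.
- Y. Li [LiY] proved the aspherical statement in Liouville domains with a cyclic dilation, and left a conjecture for certain closed Kähler manifolds [LiY, §5.2]. The recent advances [FL] and [LiS] concern Liouville domains and $\mathbb C^n$.

### New results

Throughout, $L$ is closed, connected and aspherical, with fundamental group $\pi$. Call $g\in\pi$ *virtually central* if its centraliser $Z(g)$ has finite index. We use the following condition, which is vacuous when $L$ is orientable.

> **(O)** For every orientation-reversing $g\in\pi$, the group $Z(g)$ has cohomological dimension at most $n-2$.

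**Theorem A.** *Let $L\subset X$ be an aspherical Lagrangian satisfying (O), and suppose that (1) holds. Then there are disjoint, possibly empty, subsets $I_1,I_2\subset\{1,\dots,l\}$ and maps $u_1,u_2:(D^2,\partial D^2)\to(X,L)$ such that:*

1. *each $\partial u_j$ represents a nontrivial virtually central element of $\pi$;*
2. *$\omega(u_j)>0$ and $\omega(u_1)+\omega(u_2)\le\omega(A)$;*
3. *$\mu(u_j)=2+\sum_{i\in I_j}(\deg a_i-2)$.*

**Corollary B.** *Let $X$ be a uniruled projective manifold with any Kähler form, or let $X$ be uniruled in the sense of [MW]. Every orientable aspherical Lagrangian in $X$ bounds a disc of Maslov index 2 and positive area whose boundary is nontrivial and virtually central.*

**Corollary C.** *No closed Sol manifold is Lagrangian in a uniruled symplectic six-manifold. For a closed orientable prime 3-manifold, the following are equivalent:*

1. *it is Lagrangian in some uniruled symplectic six-manifold;*
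2. *it is a component of the real locus of a smooth projective uniruled threefold;*
3. *it is Seifert fibred.*

**Corollary D.** *Let $L$ be an aspherical Lagrangian in a uniruled manifold. If $L$ is orientable, its Euler characteristic is zero. If $n\ge3$, then $\pi$ is not word-hyperbolic, whether or not $L$ is orientable.*

Condition (O) cannot be dropped, since the real loci of blow-ups of $\mathbb P^2$ include all non-orientable hyperbolic surfaces. We do not claim that the discs $u_j$ are holomorphic. Corollary C removes Kollár's exceptions for prime components, but does not address connected sums.

### Method

The idea comes from the *planarity* of Moreno and Zhou [MZ]. They regard the count of rational curves through a point as a functional on a bar complex. They measure the least word length at which it is nonzero, and control this length by index and parity arguments. We apply this idea to $T^*L$, replacing symplectic field theory by a finite-dimensional topological model.

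Discs on $L$ give a Maurer–Cartan element $m$. We construct a gauge-invariant sum over trees $\theta(m)$, the analogue of their functional, and prove that it equals the point-constrained Gromov–Witten potential of $X$. An index count then shows that, in a suitable gauge, every contribution to $\theta$ needs two inputs of top dimension. Only virtually central classes supply such inputs.

The Maurer–Cartan element and the use of asphericity follow [Fu06]. The chain model adapts those of Irie [Ir] and Wang [Wa]. The tree sum is a form of Kontsevich's ribbon graph cycle [Kon, CV]. For monotone tori, Proposition 5 parallels Tonkonog's period formula [To].

The analytic input is Fukaya's cyclically symmetric perturbation theorem, stated in §4, together with the standard Gromov–Witten axioms.

## 2. A Lie algebra of polygons

All complexes are over $\mathbb C$ and carry a parity, and we use the Koszul sign rule. Let $\lambda$ be the orientation local system of $L$, with parity $n$. Fix a character $\chi:H_2(X;\mathbb Z)\to\mathbb C^\times$. We consider only loops in $L$ that are null-homologous in $X$.

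### Coefficients

Given a loop $\gamma$, extend $\gamma^*TL\otimes\mathbb C$ over the disc, and choose a Cauchy–Riemann operator with boundary condition $\gamma^*TL$. Let $\mathfrak o_\gamma$ be the orientation line of its index, with parity $n+w_1(\gamma)$. It is canonically independent of the extension: two extensions differ by a bundle over $S^2$, whose index has a complex orientation, and $\pi_2(GL_n\mathbb C)=0$.

Let $\mathfrak l_\gamma$ be the even line spanned by symbols $[c]$, where $c$ is a 2-chain in $X$ bounding $\gamma$, subject to $[c+z]=\chi(z)[c]$ for cycles $z$. Put $\mathfrak d_\gamma=\mathfrak o_\gamma\otimes\mathfrak l_\gamma$. This is a local system on the loop space, invariant under reparametrisation. If $L$ is spin and $\chi=1$, it is trivial.

We use two standard properties (see [FOOO09, Chapter 8] and [Se, §11] for linear gluing).

**(D1)** If $\gamma$ and $\gamma'$ meet at $x$, linear gluing and addition of chains give an associative isomorphism
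$$\mathfrak d_\gamma\otimes\mathfrak d_{\gamma'}\otimes\lambda_x^{-1}\to\mathfrak d_{\gamma\#\gamma'}.$$
It uses the difference of the two evaluations in $T_xL$. So exchanging the loops changes it by $(-1)^n$, besides the Koszul sign.

**(D2)** If $\gamma$ is contractible and $x$ is a point on it, then $\mathfrak d_\gamma=\lambda_x$ canonically. Indeed, this holds for constant loops, and the contraction to $x$ is unique up to homotopy because $\pi_2(L)=0$.

### Chains

Let $S$ be a cyclically ordered set with $k\ge1$ elements. A point of $P_S$ consists of points $x_s\in L$ for $s\in S$, and a homotopy class of paths from each $x_s$ to the next. Thus $P_S$ is a covering space of $L^S$, with evaluation maps $\mathrm{ev}_s:P_S\to L$.

The components of $P_S$ are indexed by the conjugacy class $[g]$ of the resulting loop. The component of $[g]$ is $\tilde L^k/Z(g)$, which is homotopy equivalent to the $n$-manifold $\tilde L/Z(g)$. The marked loops representing a given point of $P_S$ form a contractible space, so $\mathfrak d$ descends to $P_S$.

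Let $\det S=\Lambda^k\mathbb C^S$, with parity $k$. Let $C(S)$ be the complex of currents on $P_S$, with coefficients in $\mathfrak d\otimes\det S$, spanned by pushforwards $\varphi_*(U,\alpha)$ where:

- $U$ is a manifold with corners;
- $\alpha$ is a compactly supported form on $U$ with the appropriate twisted coefficients;
- $\varphi:U\to P_S$ is smooth, and each $\mathrm{ev}_s\circ\varphi$ is a submersion on every corner stratum.

The *dimension* of this current is $\dim U-\deg\alpha$. Its parity is its dimension plus the parity of its coefficient line. We write $d$ for the boundary operator.

**Lemma 1.** *The $[g]$-summand of $C(S)$ has homology $H_*(\tilde L/Z(g);\mathfrak d)\otimes\det S$. This vanishes in dimensions above $n$. In dimension $n$ it has rank at most one, and it vanishes unless $g$ is virtually central.*

*Proof.* Choose diffeomorphisms $f_b$ of $L$, parametrised by a ball, such that $f_0=\mathrm{id}$ and $b\mapsto f_b(x)$ is a submersion for each $x$. Let them act separately on each factor of $L^S$, and lift to diffeomorphisms $F_b$ of $P_S$.

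Averaging over $b$ with a bump density turns compactly supported currents into smooth forms. The family $F_{\tau b}$, $0\le\tau\le1$, gives a chain homotopy from the identity to this averaging operator. The homotopy preserves smooth forms. It also preserves $C(S)$, because $\mathrm{ev}_s\circ F_b=f_{b_s}\circ\mathrm{ev}_s$.

So $C(S)$ is quasi-isomorphic to its subcomplex of compactly supported smooth forms, which computes homology. The last assertions hold because $\tilde L/Z(g)$ is a connected $n$-manifold, compact exactly when $Z(g)$ has finite index. ∎

### The bracket

Given $s'\in S'$ and $s''\in S''$, splice the two cyclic orders and delete $s',s''$. Suppose the result $S$ is nonempty. Concatenation gives a map $P_{S'}\times_LP_{S''}\to P_S$, where the fibre product is $\{x_{s'}=x_{s''}\}$.

For $x\in C(S')$ and $y\in C(S'')$, define $x\circ_{s',s''}y\in C(S)$ in three steps:

1. intersect $x\times y$ with the fibre product, using its $\lambda^{-1}$-valued Thom class;
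2. apply (D1) and contract the factor $s'\wedge s''$ in $\det S'\otimes\det S''$;
3. push forward to $P_S$.

The submersion condition makes the intersection transverse, and the result satisfies that condition again. The intersection is a limit of products with Thom forms, so it depends only on the currents $x$ and $y$.

This operation is an even, associative chain map. When the inputs are exchanged, the signs $(-1)^n$ from the Thom class and from (D1) cancel, while $s'\wedge s''$ changes sign. Hence
$$x\circ_{s',s''}y=-(-1)^{|x||y|}\,y\circ_{s'',s'}x.\tag{2}$$

Let $\mathfrak g_k$ be the rotation-invariant part of $C(S)$ for $|S|=k$, and put $\mathfrak g=\bigoplus_{k\ge1}\mathfrak g_k$. Define
$$[x,y]_S=\sum x_{S'}\circ_{s',s''}y_{S''},$$
summing over all ways, up to isomorphism, of presenting $S$ as an ordered splice. The bracket is graded antisymmetric by (2). In the Jacobi sum, each three-vertex tree occurs twice, with opposite signs by associativity and (2). So $\mathfrak g$ is a dg Lie algebra.

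Define the *weight* of a homogeneous $x\in\mathfrak g_k$ by
$$\operatorname{wt}x=\dim x-(n-3+k).$$
Directly from the definitions,
$$\operatorname{wt}[x,y]=\operatorname{wt}x+\operatorname{wt}y-1,\qquad |x|\equiv\operatorname{wt}x+w_1(g)+1\pmod 2,\tag{3}$$
where in the second formula $x$ lies in the $[g]$-summand.

## 3. The tree functional

Let $R$ be a finite-dimensional local commutative $\mathbb C$-algebra whose maximal ideal satisfies $\mathfrak m^N=0$. Put
$$F^p=\sum_{k-2+2j\ge p}\mathfrak g_k\otimes\mathfrak m^j,\qquad \mathfrak n=F^1/F^{2N+1}.$$
Since $[F^p,F^q]\subset F^{p+q}$, the dg Lie algebra $\mathfrak n$ is nilpotent.

A *Maurer–Cartan element* is an odd $m\in\mathfrak n$ with $dm+\frac12[m,m]=0$. For even $y\in\mathfrak n$, the equation
$$\partial_\tau m_\tau=dy+[m_\tau,y],\qquad m_0=m,\tag{4}$$
has a solution polynomial in $\tau$, consisting of Maurer–Cartan elements. These flows generate *gauge equivalence*.

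### The target complex

Let $Q_r=\tilde L^r/\pi$. Let $K_r$ be the complex of compactly supported $\lambda$-valued currents on $Q_r$ that are alternating under permutation of the coordinates. Let $f:K_r\to K_{r-1}$ forget the first coordinate, with $f=0$ on $K_1$. Alternation gives $f^2=0$. Therefore
$$Dz=dz+(-1)^{|z|+r+1}fz\qquad(z\in K_r)$$
is a differential on $K=\bigoplus_{r\ge1}K_r$. It lowers the total degree $\dim z+r-1$ by one.

The diagonal $L\to Q_r$ is a homotopy equivalence fixed by all permutations. So permutations act trivially on homology, and $K_r$ is acyclic for $r\ge2$. Filtering by $r$ shows that the inclusion of $K_1$ is a quasi-isomorphism. In particular,
$$H_n(K)=H_n(L;\lambda)=\mathbb C.\tag{5}$$

### Trees

Let $\Gamma$ be a planar tree with $r\ge1$ numbered, directed edges $e_1,\dots,e_r$. Such a tree has no nontrivial automorphisms. The half-edges at a vertex $v$ form a cyclically ordered set $S_v$. Let $P_\Gamma\subset\prod_vP_{S_v}$ be the locus where the two points belonging to each edge agree.

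Walking around $\Gamma$ concatenates all the paths into one loop. Let $P^0_\Gamma$ be the union of the components on which this loop is contractible, and there lift the loop to $\tilde L$. The walk crosses each $e_i$ exactly once in the direction of $e_i$. Recording these $r$ points of the lift defines a map $P_\Gamma^0\to Q_r$.

Order the vertices as $v_0,\dots,v_r$, and put $\partial e=\text{head}-\text{tail}$. Let $\operatorname{sgn}\Gamma=\pm1$ be the determinant of $(v_0,\partial e_1,\dots,\partial e_r)$ in the basis $(v_0,\dots,v_r)$. Reordering the vertices multiplies it by the sign of the permutation.

Given an odd $m\in\mathfrak n$, start with
$$\operatorname{sgn}\Gamma\cdot m_{S_{v_0}}\times\dots\times m_{S_{v_r}}.$$
Perform steps 1 and 2 of the composition along every edge, with the tail first. Restrict to $P^0_\Gamma$, apply (D2), and push forward to $Q_r$. The result $m_\Gamma$ does not depend on the vertex order, because $m$ is odd. Set
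$$Z_r(m)=2^{-r}\sum_\Gamma m_\Gamma,\qquad Z(m)=\sum_{r\ge1}Z_r(m).$$
Renumbering the edges shows that $Z_r$ is alternating. Its parity is $r+1$.

We have $\sum_v(|S_v|-2)=-2$ and $\mathfrak m^N=0$. So in any nonzero term, the filtration levels of the inputs sum to less than $2N$. Hence $Z(m)$ is a finite sum and is well defined on the quotient $\mathfrak n$.

Suppose the input at $v$ has weight $\nu_v$. Then the term has dimension
$$\sum_v(\nu_v+n-3+|S_v|)-rn=\sum_v\nu_v+n-3-r.$$
Consequently,
$$\text{a term has total degree } n\iff\sum_v\nu_v=4.\tag{6}$$

**Lemma 2.** *If $m$ is Maurer–Cartan, then $dZ_r=-fZ_{r+1}$ for $r\ge1$. Thus $DZ(m)=0$.*

*Proof.* Apply the Leibniz rule to $m_\Gamma$. For the term in which $d$ acts at $v$, put $v$ first in the vertex order, and substitute
$$dm_{S_v}=-\tfrac12\sum m_{S'}\circ m_{S''}.$$
Each splice expands $v$ into a directed edge $v'\to v''$. Number this edge first, and call the resulting tree $\Gamma'$. Every tree with $r+1$ edges arises exactly once in this way.

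Order the vertices of $\Gamma'$ starting with $v',v''$. Then $\operatorname{sgn}\Gamma'=\operatorname{sgn}\Gamma$, since both equal the minor of $(\partial e_1,\dots,\partial e_r)$ on the remaining vertices. By associativity, the term is $-\frac12fm_{\Gamma'}$. Summing proves the lemma. ∎

Define $\theta(m)\in R$ to be the class, under (5), of the part of $Z(m)$ in total degree $n$.

**Lemma 3.** *The functional $\theta$ is gauge invariant.*

*Proof.* Equation (4) says that $M=m_\tau+d\tau\,y$ is Maurer–Cartan over the algebra of polynomial forms in $\tau$. The proof of Lemma 2 applies to $M$ unchanged. Write $Z_r(M)=Z_r(m_\tau)+d\tau\,Y_r$. The coefficient of $d\tau$ in Lemma 2 gives
$$\partial_\tau Z_r(m_\tau)=dY_r-fY_{r+1}.$$
Since $Y_r$ has parity $r$, this says that $\partial_\tau Z(m_\tau)=DY$. ∎

## 4. The functional counts spheres through a point

Fix a compatible almost complex structure. Let $\mathcal M_{I,S}(\beta)$ be the compactified moduli space of stable discs in class $\beta\in H_2(X,L;\mathbb Z)$. Its interior marked points are labelled by $I$, and its cyclically ordered boundary marked points by $S$.

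We use the following result, from [Fu10, Theorems 3.1 and 5.1, Corollaries 3.1 and 5.1]. The case $I=\emptyset$ is summarised in [Fu11, §4]. For interior marked points see also [AFOOO, §7].

**Theorem (Fukaya).** *Fix bounds on $\omega(\beta)$, $|I|$ and $|S|$. The spaces $\mathcal M_{I,S}(\beta)$, including those with $S=\emptyset$, carry Kuranishi structures with corners of dimension $n-3+\mu(\beta)+|S|+2|I|$. They carry continuous families of multisections, transverse to zero, with the following properties.*

- **(F1)** *Each single boundary evaluation $\mathrm{ev}_s$ is a submersion on the perturbed zero sets, on every corner stratum.*
- **(F2)** *The data are invariant under rotation of $S$.*
- **(F3)** *The boundary consists of the fibre products $\mathcal M_{I',S'}(\beta')\times_L\mathcal M_{I'',S''}(\beta'')$, taken modulo exchange of the factors, and the data restrict to the fibre product data. Here $\beta'+\beta''=\beta$, $I'\sqcup I''=I$, and $S$ is a splice of $S'$ and $S''$.*
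- **(F4)** *When $S=\emptyset$, there are additional closed boundary faces $\mathcal M^{\rm sph}_{I\sqcup\{0\}}(A')\times_XL$, on which the boundary circle has collapsed. Here $A'\in H_2(X;\mathbb Z)$ ranges over the classes with image $\beta$.*

The relative spin hypothesis in these references serves only to orient the moduli spaces. We keep the orientation line as a local system instead. Stokes' formula and the fibre product formula for such perturbations are in [Fu10, §4] and [FOOO20].

Fix $E>0$ and closed forms $a_1,\dots,a_\ell$ on $X$ of even degree. Let $G\subset H_2(X,L;\mathbb Z)$ be the monoid generated by the classes of holomorphic discs and spheres. Its nonzero elements have positive area. By Gromov compactness, only finitely many have area at most $E$. Take
$$R=\mathbb C[G]/(T^\beta:\omega(\beta)>E)\ \otimes\ \mathbb C[t_1,\dots,t_\ell]/(t_1^2,\dots,t_\ell^2),$$
and write $t_I=\prod_{i\in I}t_i$.

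Points of the Kuranishi charts are maps from nodal discs. Their boundary arcs lift the evaluation map to a smooth map $\mathcal M_{I,S}(\beta)\to P_S$. The orientation line of the moduli space is
$$\mathfrak o\otimes\det S\otimes\operatorname{or}(\mathfrak{sl}_2\mathbb R)^{-1},$$
and each disc gives a flat generator of $\mathfrak l$. After orienting $\mathfrak{sl}_2\mathbb R$, we therefore obtain odd currents
$$m_S=\sum_{\beta,I}T^\beta t_I\;\mathrm{ev}_*\Big(\mathcal M_{I,S}(\beta),\ \bigwedge_{i\in I}\mathrm{ev}_i^*a_i\Big).$$
Each is a finite sum of pushforwards from perturbed zero sets. By (F1) and (F2) they lie in $\mathfrak g\otimes R$. Stability forces $|S|\ge3$ when $(\beta,I)=(0,\emptyset)$, so they define an element $m\in\mathfrak n$.

Call an element of $\mathfrak n$ *geometric* if each of its nonzero terms, with monomial $T^\beta t_I$ and conjugacy class $[g]$, satisfies the following:

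- **(G1)** its weight is $\mu(\beta)-\sum_{i\in I}(\deg a_i-2)$;
- **(G2)** some continuous disc of class $\beta$ has boundary in $[g]$, and $g=1$ if $\beta=0$.

**Lemma 4.** *For a suitable orientation of $\mathfrak{sl}_2\mathbb R$, the element $m$ is a geometric Maurer–Cartan element.*

*Proof.* Properties (G1) and (G2) follow from the construction and the dimension formula. By Stokes' formula and (F3), $dm_S$ is half the sum of the terms $m_{S'}\circ m_{S''}$, up to signs.

On the factor $\mathfrak d$, the boundary identification is linear gluing, which is the identification used to define $\circ$. The marked points contribute the same factor $\det S$ to both sides. What remains compares the automorphisms of the glued disc with those of the two discs, the two positions of the node and the gluing parameter. This gives one universal sign. Reversing the orientation of $\mathfrak{sl}_2\mathbb R$ replaces $m$ by $-m$, so we can arrange $dm=-\frac12[m,m]$. ∎

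**Proposition 5.** *For this $m$,*
$$\theta(m)=\sum_{A',I}\varepsilon(A')\,\chi(A')\,\big\langle\mathrm{pt},(a_i)_{i\in I}\big\rangle_{A'}\,T^{A'}t_I.$$
*Here $T^{A'}$ refers to the image of $A'$ in $H_2(X,L;\mathbb Z)$, and the signs $\varepsilon(A')$ do not depend on $\chi$.*

*Proof.* **Step 1: a centre for each disc.** Let $\mathcal M^0\subset\mathcal M_{I,\emptyset}(\beta)$ be the open and closed part where the boundary loop is contractible. It contains the faces (F4). The lifts of the boundary loop to $\tilde L$ form a principal $\pi$-bundle over $\mathcal M^0$ and its charts.

The associated bundle with fibre $\tilde L$ has a smooth section $c$. To construct it, choose a smooth homotopy between the two projections $Q_2\to L$ that lifts to an equivariant interpolation $\tilde L\times\tilde L\times[0,1]\to\tilde L$. Then patch finitely many local sections, using this interpolation and smooth cutoff functions. Such functions exist on Kuranishi spaces [FOOO20, Chapter 7].

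Thus $c$ equivariantly assigns a point of $\tilde L$ to each disc with lifted boundary. We impose no boundary condition on $c$.

**Step 2: adding the centre to the tree sum.** Define $K'=\bigoplus_{r\ge1}K'_r$ in the same way as $K$, using currents on $Q_{r+1}$ that are alternating in the first $r$ coordinates. As before, $K_1'\to K'$ is a quasi-isomorphism.

The current $m_\Gamma$ comes from the fibre products of moduli spaces along $\Gamma$. By (F3), the parts of these with contractible total boundary map to codimension $r$ corners of the spaces $\mathcal M^0$. Use $c$ as an additional last coordinate in the definition of $Z_r$. This gives currents $W_r\in K'_r\otimes R$.

Stokes' formula on these fibre products has exactly the faces and signs listed in Lemma 2. The function $c$ agrees on corresponding faces, because it is pulled back from $\mathcal M^0$. Hence $dW_r=-fW_{r+1}$, and $W=\sum_{r\ge1}W_r$ is a cycle.

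**Step 3: two projections.** There are two chain maps $p,q:K'\to K$. The map $p$ forgets the last coordinate. The map $q$ forgets the first coordinate on $K_1'$ and is zero on $K_r'$ for $r\ge2$. It is a chain map by alternation on $K_2'$.

On $K_1'$, these maps are induced by the two projections $Q_2\to L$, which are homotopic. Since $K_1'\to K'$ is a quasi-isomorphism, $p$ and $q$ agree on homology. Therefore
$$[Z(m)]=[pW]=[qW].$$

**Step 4: the sphere faces.** The cycle $qW$ is the image under $c$ of the nodal boundary faces of the spaces $\mathcal M^0$. The factor $\frac12$ in $W_1$ accounts for the exchange of factors in (F3). By Stokes' formula on $\mathcal M^0$, this cycle is homologous, up to sign, to the image under $c$ of the faces (F4).

On a face (F4), the map $c$ and evaluation at the collapsed boundary together define a map to $Q_2$. So they are homotopic, and we may replace $c$ by evaluation. Under (D2), the generator of $\mathfrak l$ becomes $\chi(A')$. The boundary orientation agrees, up to a sign depending at most on $A'$, with the one induced by the complex orientation of the sphere moduli space.

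Finally, pair with a density of total mass one on $L$. Its pushforward to $X$ represents the point class. So this face contributes $\pm\chi(A')\langle\mathrm{pt},(a_i)_{i\in I}\rangle_{A'}$. ∎

## 5. Proof of Theorem A

### The index count

**Proposition 6.** *Assume (O), and let $m$ be a geometric Maurer–Cartan element. There are elements $w_g\in\mathfrak m$, indexed by virtually central conjugacy classes and almost all zero, such that:*

1. *$\theta(m)\in\mathfrak a^2$, where $\mathfrak a$ is the ideal generated by the $w_g$;*
2. *every monomial $T^\beta t_I$ occurring in $w_g$ satisfies (G2) and $\mu(\beta)=2+\sum_{i\in I}(\deg a_i-2)$.*

*Proof.* On each $[g]$-summand of each $\mathfrak g_k$, choose a linear projection $\Pi$ onto a graded space of cycles representing homology. Choose an operator $h$, raising dimension by one, such that
$$1-\Pi=dh+hd,\qquad h^2=h\Pi=\Pi h=0.$$
Then $hdh=h$. Extend both operators $R$-linearly. They preserve the filtration.

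We first make $hm=0$ by a gauge equivalence. If $hm\in F^p$, run (4) for unit time with $y=-hm$. The result is $m-dhm$ modulo $F^{p+1}$, so its image under $h$ lies in $F^{p+1}$. After finitely many steps, $hm=0$.

These flows preserve (G1), by (3). They preserve (G2), because two discs whose boundaries meet can be joined, and because $\beta'+\beta''=0$ in $G$ forces $\beta'=\beta''=0$. By Lemma 3 they do not change $\theta$.

The Maurer–Cartan equation now gives
$$m=\Pi m-\tfrac12h[m,m].\tag{7}$$

Consider a term of $\Pi m$ of weight $\nu\ge1$ with $k$ marked points. It represents a homology class of dimension $n-3+k+\nu$.

- If $\nu=1$, its loops reverse orientation, by (3). Its dimension is at least $n-1$. So it vanishes by (O) and Lemma 1.
- If $\nu\ge2$, its dimension is at least $n$. By Lemma 1 it vanishes unless $\nu=2$, $k=1$ and $g$ is virtually central.

Hence the positive-weight part of $\Pi m$ has the form $\sum_g w_g\,\eta_g$. Here $\eta_g$ has weight 2 and generates $H_n(\tilde L/Z(g);\mathfrak d)$, and we put $w_g=0$ if this group is zero. Since $k=1$ and $m\in F^1$, we have $w_g\in\mathfrak m$. Assertion 2 follows from (G1) and (G2).

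Iterating (7) expresses $m$ as a finite sum of terms built from $\Pi m$ by the operation $h[\cdot,\cdot]$. This operation adds weights, by (3). So for $\nu>0$, the weight $\nu$ part of $m$ has coefficients in $\mathfrak a^{\lceil\nu/2\rceil}$.

By (6), the weights in each term contributing to $\theta(m)$ sum to 4. The exponents $\lceil\nu/2\rceil$ of its positive-weight inputs therefore sum to at least 2. Thus $\theta(m)\in\mathfrak a^2$. ∎

### Removing the identity element

It remains to show that the class $g=1$ cannot account for the invariant (1). We do this by inserting the unit class twice.

Assume (1). The fundamental class axiom implies $\deg a_i>0$ for all $i\le l$. Take
$$E=\omega(A),\qquad \ell=l+2,\qquad a_{l+1}=a_{l+2}=1,$$
and write $\sigma_1=t_{l+1}$ and $\sigma_2=t_{l+2}$. Then
$$R=B[\sigma_1,\sigma_2]/(\sigma_1^2,\sigma_2^2),$$
where $B$ is the local ring in the other variables, with maximal ideal $\mathfrak m_B$.

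An invariant with a unit insertion vanishes in every nonzero class. In class zero, the only nonzero invariant in Proposition 5 is $\langle\mathrm{pt},1,1\rangle_0=1$. Therefore
$$\theta(m)=\Phi\pm\sigma_1\sigma_2,\qquad\Phi\in\mathfrak m_B.\tag{8}$$

The coefficient of $T^At_1\cdots t_l$ in $\Phi$ is the finite sum
$$\sum_{A'}\varepsilon(A')\chi(A')\langle\mathrm{pt},a_1,\dots,a_l\rangle_{A'},$$
taken over the classes $A'$ with the same relative class as $A$. The functions $\chi\mapsto\chi(A')$ are linearly independent. By (1), we can choose $\chi$ so that this coefficient is nonzero.

Apply Proposition 6, and write $w=w_1$. Let $\mathfrak c\subset R$ be the ideal generated by the $w_g$ with $g\ne1$. By (G2), $\mathfrak c\subset\mathfrak m_BR$. Let $\mathfrak b\subset B$ be the image of $\mathfrak c$ under $\sigma_1=\sigma_2=0$.

**Claim.** $\Phi\in\mathfrak b^2$.

By Proposition 6 we can write
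$$\theta(m)=\kappa w^2+xw+z,\qquad \kappa\in R,\quad x\in\mathfrak c,\quad z\in\mathfrak c^2.\tag{9}$$

First reduce modulo $\mathfrak m_B$. Then $w$ becomes $b_1\sigma_1+b_2\sigma_2+b_3\sigma_1\sigma_2$ with $b_i\in\mathbb C$. Let $\bar\kappa\in\mathbb C$ be the residue of $\kappa$. Comparing (8) and (9) gives $2\bar\kappa b_1b_2=\pm1$. So $\kappa$ and the $\sigma_1$-coefficient of $w$ are units.

Next return to (9), set $\sigma_2=0$, and reduce modulo $\mathfrak b$. Now $z=0$, and
$$w=\alpha+u\sigma_1,\qquad\kappa=\kappa_0+\kappa_1\sigma_1,\qquad x=x_1\sigma_1.$$
Here $u$ and $\kappa_0$ are units of $B/\mathfrak b$, while $\alpha$ and $x_1$ lie in its maximal ideal. By (8), the coefficient of $\sigma_1$ in $\theta(m)$ vanishes. Thus
$$\alpha\,(2\kappa_0u+\kappa_1\alpha+x_1)=0.$$
The second factor is a unit, so $\alpha=0$. This means that $w|_{\sigma_1=\sigma_2=0}\in\mathfrak b$. Setting $\sigma_1=\sigma_2=0$ in (9) proves the claim.

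The monomial $T^At_1\cdots t_l$ occurs in $\Phi$. By the claim, it is divisible by a product
$$T^{\beta_1}t_{I_1}\cdot T^{\beta_2}t_{I_2},$$
where $T^{\beta_j}t_{I_j}$ occurs in some $w_{g_j}$ with $g_j\neq1$. So $I_1$ and $I_2$ are disjoint subsets of $\{1,\dots,l\}$, and $\omega(\beta_1)+\omega(\beta_2)\le\omega(A)$.

By Proposition 6(2), $\beta_j$ is a nonzero element of $G$, so it has positive area. It has the stated Maslov index, and it is represented by a disc $u_j$ with boundary in the virtually central class $[g_j]$. This proves Theorem A. ∎

## 6. The corollaries

**Lemma 7.** *If $X$ is a uniruled projective manifold with a Kähler form, or is uniruled in the sense of [MW], then (1) holds with $l=1$.*

*Proof.* The projective case is the argument of Kollár and Ruan. Fix an ample class $H$ and a very general point $p$. Let $A$ be the class of a rational curve of least degree through $p$.

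Every genus zero stable map of class $A$ through $p$ has a single nonconstant component, and this component is free. So the space of two-pointed maps with first point at $p$ is regular, of complex dimension $e=c_1(A)-1\ge1$. By bend-and-break, evaluation at the second point is generically finite on this space. Hence $\langle\mathrm{pt},H^e\rangle_A>0$.

The definition in [MW] requires a nonzero fixed-domain invariant with one point insertion and $k\ge2$ insertions of $[\omega]$. By the splitting axiom, this says that the quantum power $[\omega]*[\omega]^{*(k-1)}$ pairs nontrivially with $\mathrm{pt}$. Thus $\langle\mathrm{pt},[\omega],a\rangle_A\ne0$ for some $A$ and some even class $a$. We have $A\ne0$, because $\mathrm{pt}\smile[\omega]=0$. The divisor axiom then gives $\langle\mathrm{pt},a\rangle_A\ne0$. ∎

**Proof of Corollary B.** Apply Theorem A with $l=1$. One of the disjoint sets $I_1,I_2$ is empty, and the corresponding disc has Maslov index 2. ∎

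**Proof of Corollary C.** A closed Sol manifold is either a torus bundle with hyperbolic monodromy, or an orientable manifold doubly covered by one [MW, §1].

For a torus bundle, $\pi=\mathbb Z^2\rtimes\mathbb Z$, and no nonzero power of the monodromy fixes a nonzero vector. So the nontrivial elements of $\mathbb Z^2$ have centraliser $\mathbb Z^2$, and the elements outside $\mathbb Z^2$ have cyclic centraliser. Hence no nontrivial element is virtually central. Orientation-reversing elements lie outside $\mathbb Z^2$, so (O) holds.

In the second case (O) is vacuous. Since $\pi$ is torsion-free, the square of a nontrivial virtually central element would be nontrivial and virtually central in the torus bundle group. Theorem A therefore excludes both cases.

For the equivalence, (3)⇒(2) is [HM, Theorem 1.1]. The implication (2)⇒(1) follows from Lemma 7, because a real locus is Lagrangian for the Fubini–Study form.

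Assume (1). An orientable prime 3-manifold that is not aspherical is $S^1\times S^2$ or, by Perelman's theorem, spherical. In both cases it is Seifert fibred. If it is aspherical, Theorem A gives a finite cover whose fundamental group has an infinite cyclic central subgroup. This cover is Seifert fibred by the theorem of Casson–Jungreis and Gabai. By Scott's theorem, so is the manifold itself. See [AFW] for these results. ∎

**Proof of Corollary D.** If $L$ is orientable, Theorem A gives a finite cover whose fundamental group has nontrivial centre. Its Euler characteristic vanishes by Gottlieb's theorem [Go], and hence so does that of $L$.

Suppose that $\pi$ is word-hyperbolic and $n\ge3$. Since $\pi$ is torsion-free, every nontrivial element has infinite cyclic centraliser. So (O) holds. These centralisers have infinite index, because $\pi$ has cohomological dimension $n$. This contradicts Theorem A. ∎
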